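\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sK}{\mathsf K}
\newcommand{\cone}{\mathsf c}
\newcommand{\susp}{\mathsf s}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\id}{\mathsf{id}}
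\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Wh}{\mathsf{Wh}}
\newcommand{\cH}{\mathcal H}
\newcommand{\BG}{\overline{\mathsf B\Gamma}{}^{\mathsf{PL}}}

\begin{document}

\title[Milnor's conjecture for PL homeomorphisms]{Integration over strata and Milnor's conjecture for PL homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This work studies the homology of groups of piecewise linear homeomorphisms with the discrete topology. Our main theorem shows that the analogue for these groups of Milnor's conjecture on Lie groups is false, at every prime and for every oriented manifold of sufficiently large dimension. The failure is measured by independent integral classes indexed by rooted trees, whose number grows exponentially with the degree. To construct the classes, we let finitely many homeomorphisms stratify the manifold and integrate their tangent cones over the strata. This operation satisfies forms of excision and Fubini's theorem, and it can be iterated. The iteration starts from one class of degree four, obtained from smooth torsion and nonabelian Poincar\'e duality.
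\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper compares a group of piecewise linear homeomorphisms with its underlying discrete group, using the local-to-global methods of stratified spaces. We begin with the history of such comparisons.

\medskip

A topological group $G$ has an underlying discrete group $G^\delta$, and the map $\sB G^\delta\to \sB G$ classifies the passage from flat bundles to bundles. Milnor conjectured in~\cite{milnor} that, for a Lie group, this map is an isomorphism on homology with finite coefficients. Suslin proved the conjecture for the real and complex general linear groups in a stable range~\cite{suslin}. For the homeomorphism group of a compact manifold the map is even an integral homology isomorphism, by work of Mather, Thurston and McDuff~\cite{mather,thurston,mcduff}. Tsuboi proved the same for $C^1$ diffeomorphisms~\cite{tsuboi}.

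\medskip

The piecewise linear case has been studied in dimensions one and two. There the difference between $\sB G^\delta$ and $\sB G$ is governed by the Haefliger space $\BG_n$ of framed PL foliations of codimension $n$. Greenberg identified $\BG_1$ with the join of two copies of $\sB\RR^\delta$, which is acyclic with finite coefficients~\cite{greenberg1}. He also built a model in codimension two out of Lie groups made discrete~\cite{greenberg2}, and Nariman used it to prove that $\BG_2$ is $4$-connected~\cite{nariman2}. With this evidence, Nariman raises the analogue of Milnor's conjecture for PL homeomorphisms in~\cite[\S9]{problems}. We take it in the following form. Write $\PL_c(M)$ for the simplicial group of compactly supported, orientation preserving PL homeomorphisms of $M$, and $\PL_c^\delta(M)$ for its discrete group of vertices.

\begin{question}\label{question}
Is $\sB\PL_c^\delta(M)\to\sB\PL_c(M)$ an isomorphism on homology with $\FF_p$ coefficients? Is $\BG_n$ acyclic with $\FF_p$ coefficients?
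\end{question}

Our main result answers this question in the negative and bounds the size of the failure from below. Its statement uses one piece of terminology.

\begin{definition}\label{trees}
A \emph{tree} is an isomorphism class of finite rooted trees in which each vertex other than a leaf has at least two children. The tree with a single vertex has one leaf and height $0$. We write $t(r,h)$ for the number of trees with $r$ leaves and height at most $h$.
\end{definition}

\begin{theorem}[Theorem~\ref{main}]
There is an integer $n_0$ with the following property. Let $r\geq 2$ and $h\geq 1$, and let $M$ be a nonempty oriented PL manifold of dimension $n\geq n_0+2h$. Then there is a surjection
\[
\sH_{4r+1}\bigl(\sB\PL_c(M),\sB\PL_c^\delta(M);\ZZ\bigr)\longrightarrow \ZZ^{t(r,h)}~.
\]
\end{theorem}

One has $t(r,1)=1$ for every $r$. A tree with $r$ leaves has height less than $r$, and the numbers $t(r,r-1)$ for $r=1,2,\dots$ are
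\[
1,~1,~2,~5,~12,~33,~90,~261,~\dots~.
\]
They count series-parallel networks and grow exponentially, at a rate of about $3.56$; see~\cite{riordan}.

\begin{cor}[Corollary~\ref{milnor-fails}]
In every dimension $n\geq n_0+2$, both parts of Question~\ref{question} have a negative answer, for every prime $p$ and every nonempty oriented $M$. Moreover $\pi_{n+4r}\bigl(\BG_n\bigr)$ has rank at least $t(r,h)$ whenever $n\geq n_0+2h$.
\end{cor}

The method resembles the factorization homology of stratified spaces of Ayala, Francis and Tanaka~\cite{aft}. In that theory one attaches data to the local models $\RR^i\times\sC(Z)$ of a stratified space, integrates these data over the space, and computes the result by excision and pushforward. A PL manifold has no preferred stratification, but a simplex of the bar construction on $\PL_c^\delta(M)$ does provide one. Along each stratum, the homeomorphisms in the simplex induce constant automorphisms of the local model. We integrate these automorphisms against the Euler characteristic. Automorphisms of a local model are themselves piecewise linear, so the integration can be repeated, and the trees record how it is interleaved with cup products.

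\medskip

After a section of recollections, the argument falls into three parts.

\medskip

The first part constructs the integration maps. The main one is an operator $\Lambda$ on the stable homology of the groups $G_n$ of piecewise linear automorphisms of the cone $\RR^n$. Excision (Lemma~\ref{excision}) localizes $\Lambda$ at points where several supports meet. A Fubini formula (Lemma~\ref{fubini}) shows that it is stable.

\medskip

The second part provides a class to start from. We thicken any flat bundle of polyhedral cones to a smooth bundle of compact manifolds, whose smooth torsion gives an integer valued functional on $\sH_4(G_n)$. Proposition~\ref{seed} shows that this functional is nonzero on a class with compact support. The proof combines the Borel regulator with the Mather--Thurston theorem, which is the form that nonabelian Poincar\'e duality takes for flat bundles.

\medskip

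The last part builds the cycles. Given classes with disjoint supports, we suspend them so that their north poles coincide and their south poles do not. The operator $\Lambda$ recovers the product of the original classes from this new one. Each product of known classes therefore yields a new primitive class, and this is the recursion that generates trees.

\medskip

Several ingredients are due to others. Integration against the Euler characteristic is that of Viro and Schapira~\cite{viro,schapira}, and $\Lambda$ is a group homological version of the link operator of McCrory and Parusi\'nski~\cite{mp}. Summing over the singularities of a PL map to obtain a cocycle goes back, in dimension one, to Ghys and Sergiescu~\cite{gs}. Groups of germs are central to Greenberg's models. The use of Borel classes to distinguish smooth bundles from topological ones is due to Bismut and Lott~\cite{bl} and to Dwyer, Weiss and Williams~\cite{dww}.

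\begin{remark}
We prove lower bounds only, and we do not compute $n_0$. Dimensions $2\leq n<n_0+2$ are not treated, and nothing here bears on Milnor's conjecture for Lie groups.

Throughout, homology has rational coefficients unless others are indicated. PL manifolds are oriented and without boundary unless stated otherwise, and their homeomorphisms preserve orientation. We use the basic facts of PL topology as found in~\cite{rs}.
\end{remark}

\section{Recollections}

In this section we fix notation for the groups involved and state the two theories that we use as input.

\subsection{Homeomorphisms and cones}

Let $A_n:=\PL_c^\delta(\RR^n)$, with $n\geq 2$. The simplicial group $\PL_c(\RR^n)$ is contractible, by the Alexander trick.

An orientation preserving embedding of $p$ disjoint copies of $\RR^n$ in a connected $n$-manifold $M$ induces a homomorphism $A_n^p\to\PL_c^\delta(M)$. By the disc theorem, two such embeddings agree on any given compact set after composing one of them with an element of $\PL_c^\delta(M)$. The induced map on homology is therefore independent of the embedding. Taking $M=\RR^n$ makes $\sH_*(A_n)$ a connected, commutative and cocommutative Hopf algebra. From the Milnor--Moore theorem~\cite{mm} we obtain the following.

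\begin{observation}\label{hopf}
Each class of positive degree in $\sH_*(A_n)$ is uniquely the sum of a primitive class, its \emph{primitive part}, and a linear combination of products of classes of positive degree.
\end{observation}

A \emph{cone} is a finite union of convex polyhedral cones, with apex $0$, in a Euclidean space. A map from a cone to a Euclidean space is \emph{conical} if it is linear on each member of some finite covering by convex polyhedral cones. A compact polyhedron $L\subset\RR^q$ determines the cone $\sC(L)$ spanned by $L\times\{1\}$, and PL maps of $L$ extend homogeneously to conical maps.

\begin{definition}
The group $G_n$ is the discrete group of orientation preserving conical homeomorphisms of $\RR^n$. The \emph{stabilization} $\sigma\colon G_n\to G_{n+1}$ is given by $g\mapsto g\times\id_\RR$. We denote the stable homology by
\[
\cH_*~:=~\operatorname*{colim}_n~\sH_*(G_n)~.
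\]
It is a graded coalgebra.
\end{definition}

Conjugation by an orientation reversing conical homeomorphism of $\RR^n$ becomes inner after applying $\sigma$. So choices of orientation do not affect classes in $\cH_*$.

Identify $S^m$ with the boundary of a cube centered at $0$, so that $\sC(S^m)=\RR^{m+1}$. An embedding $\RR^m\subset S^m$ then gives the \emph{cone} homomorphism
\[
\cone\colon A_m\longrightarrow\PL_c^\delta(S^m)\longrightarrow G_{m+1}~.
\]
We also write $\cone$ for the resulting map of coalgebras $\sH_*(A_m)\to\cH_*$.

Next regard $\RR^m$ as the interior of a hemisphere $D\subset S^m$. For $g\in A_m$, the homeomorphism $g*\id$ of the join $S^m*S^0\cong S^{m+1}$ is supported in the ball $D*S^0$. Identifying a larger open ball with $\RR^{m+1}$ defines the \emph{suspension} homomorphism $\susp\colon A_m\to A_{m+1}$. Since $\sC(S^m*S^0)\cong\sC(S^m)\times\RR$, we have
\begin{equation}\label{cs}
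\cone\circ\susp~=~\cone\colon\sH_*(A_m)\longrightarrow\cH_*~.
\end{equation}

\subsection{Nonabelian Poincar\'e duality}

Let $\overline{\sB}(M)$ denote the homotopy fiber of $\sB\PL_c^\delta(M)\to\sB\PL_c(M)$. It is connected, and $\overline{\sB}(\RR^m)\simeq\sB A_m$. The following PL version of the Mather--Thurston theorem is due to Nariman. The connectivity statement in it is due to Haefliger.

\begin{theorem}[\cite{nariman1}, \cite{haefliger}]\label{MT}
Let $M$ be a closed PL $m$-manifold or $\RR^m$. There is a fibration over $M$ with a base section, whose fiber is the $(m-1)$-connected space $\BG_m$, and there is an integral homology equivalence from $\overline{\sB}(M)$ to its space of compactly supported sections. These are natural for open embeddings.
\end{theorem}

\begin{cor}\label{local}
If $M$ is a closed $7$-connected PL $m$-manifold with $m\geq 16$, then $\sH_q(A_m)\to\sH_q\bigl(\overline{\sB}(M)\bigr)$ is an isomorphism for $q\leq 5$. In these degrees $\pi_0\PL_c(M)$ acts trivially on $\sH_q\bigl(\overline{\sB}(M)\bigr)$.
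\end{cor}

\begin{proof}
The complement of an open ball in $M$ has the homotopy type of a complex of dimension at most $m-8$. The space of sections over it is therefore $7$-connected. The fiber of restriction to this complement is the space of sections supported in the ball, which proves the first statement.

The group $\pi_0\PL_c(M)$ acts on $\overline{\sB}(M)$ by conjugation. Each of its elements has a representative fixing the ball pointwise. That representative acts trivially on classes coming from $A_m$.
\end{proof}

\subsection{Smooth torsion}

Let $b$ denote the Borel regulator in degree five, regarded as a map of spectra $\sK(\QQ)\to\Sigma^5\sH\RR$. It is nonzero on $\sK_5(\ZZ)$, which has rank one~\cite{borel}. A local system $V$ of finite dimensional rational vector spaces over a space $B$ has a class $b(V)\in\sH^5(B;\RR)$, and $b(V^*)=-b(V)$. A trivialization of $V$ over $B_0\subset B$ lifts this class to $\sH^5(B,B_0;\RR)$.

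A bundle is \emph{unipotent} if the rational homology of its fibers is an iterated extension of trivial local systems.

\begin{theorem}[\cite{dww}, \cite{bdkw}, \cite{igusa}]\label{torsion}
Each unipotent smooth bundle $W\to B$ of compact manifolds with boundary, over a compact manifold, has a \emph{torsion} class $\tau(W)\in\sH^4(B;\RR)$. It is natural under pullback, vanishes for trivial bundles, is unaffected by rounding corners, and has these properties.
\begin{enumerate}
\item $\tau(W\times[0,1])=\tau(W)$.
\item Suppose $W$ is obtained by gluing $W_1$ and $W_2$ along a codimension zero subbundle $W_0$ of their vertical boundaries, and that all of these are unipotent. Then $\tau(W)=\tau(W_1)+\tau(W_2)-\tau(W_0)$.
\item Let $B$ be a compact oriented $5$-manifold. Let $W\to B$ be any smooth bundle of compact manifolds whose fiberwise homology $\sH_i(W/B)$ is trivialized over $\partial B$. Then
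\[
\bigl\langle\tau(W_{|\partial B}),[\partial B]\bigr\rangle~=~\pm\sum_i(-1)^i\bigl\langle b\bigl(\sH_i(W/B)\bigr),[B,\partial B]\bigr\rangle~.
\]
\item The values of all the classes $\tau(W)$ on integral cycles lie in one infinite cyclic subgroup of $\RR$.
\end{enumerate}
\end{theorem}

The first two properties are stability and additivity, for which see~\cite{bdkw} and~\cite{igusa}. The other two follow from the definition, which we recall. The smooth index theorem of~\cite{dww} naturally factors the map $\sum_i(-1)^i\sH_i(W/B)\colon B\to\Omega^\infty\sK(\QQ)$ through the unit $\mathbb S\to\sK(\QQ)$ from the sphere spectrum. Where the homology is unipotent, this gives a map to $\Omega^\infty\Wh$, where $\Wh$ is the fiber of the unit. The class $\tau$ is pulled back from the map $\Wh\to\Sigma^4\sH\RR$ induced by $b$, which gives (3). Property (4) holds because $\pi_4\Wh$ is finitely generated of rank one, and the Hurewicz map of a bounded below spectrum has cokernel of finite exponent in each degree.

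We rescale $b$, and with it $\tau$, so that the cyclic group in (4) is $\ZZ$.

\section{Integration}

In this section we integrate tangent cones over strata, and we establish the two rules by which such integrals are computed.

\subsection{The Euler transfer}

Let $f$ be a compactly supported function from a polyhedron to an abelian group, constant on each open simplex of some triangulation. Its \emph{Euler integral} is
\[
\int f\,d\chi~:=~\sum_\alpha(-1)^{\dim\alpha}f(\alpha)~,
\]
where $\alpha$ runs over the open simplices. This does not depend on the triangulation, so it is invariant under PL homeomorphisms. We integrate over the sphere of rays in $\RR^n$ in the same way, using simplicial fans. The Euler integral is then invariant under $G_n$.

For $g\in G_n$ and $x\neq 0$, define $D_xg\in G_n$ by requiring
\[
g(x+v)=g(x)+D_xg(v)\qquad\text{for all small }v~.
\]
If $g$ is linear on the cones of a fan, then $x\mapsto D_xg$ is constant on the relative interior of each cone. The chain rule $D_x(gg')=D_{g'x}g\circ D_xg'$ holds.

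Similarly, let $M$ be a PL $n$-manifold, and fix a triangulation of it. The tangent cones of $M$ at the points of an open simplex are identified with one another by translation. Choose, for each open simplex, an oriented conical identification of this cone with $\RR^n$. Then $g\in\PL_c^\delta(M)$ has a derivative $D_xg\in G_n$ at each $x\in M$. It satisfies the chain rule, is constant on the open simplices of some subdivision, and is the identity wherever the germ of $g$ is.

\begin{construction}\label{transfer}
Let $\Gamma$ be either $\PL_c^\delta(M)$ acting on $M$, or $G_n$ acting on the sphere of rays. Define a map from the normalized bar complex of $\Gamma$ to that of $G_n$, in positive degrees, by
\[
[g_1|\cdots|g_j]~\longmapsto~\int\bigl[D_{x_1}g_1|\cdots|D_{x_j}g_j\bigr]\,d\chi(x)~,
\qquad x_i:=g_{i+1}\cdots g_jx~.
\]
The integrand takes values in the group of normalized integral $j$-chains of $G_n$. It has compact support because a symbol with an identity entry is zero.

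This map commutes with the first face trivially, and with the inner faces by the chain rule. It commutes with the last face by the change of variable $x\mapsto g_jx$. We obtain maps, defined on integral homology in positive degrees,
\[
\tr_M\colon\sH_j\bigl(\PL_c^\delta(M)\bigr)\longrightarrow\sH_j(G_n)
\qquad\text{and}\qquad
\Lambda_n\colon\sH_j(G_n)\longrightarrow\sH_j(G_n)~.
\]
\end{construction}

\subsection{Excision and Fubini}

\begin{lemma}[Excision]\label{excision}
Let $\Gamma$ be as in Construction~\ref{transfer}, and let $\Gamma_1\times\dots\times\Gamma_p\to\Gamma$ be a homomorphism. Suppose that $\Gamma_i$ is supported in a closed set $K_i$ which is invariant under the whole product. Let $y_i\in\sH_*(\Gamma_i)$ have positive degree, and let $y=y_1\times\dots\times y_p$.
\begin{enumerate}
\item If $\bigcap_iK_i$ is empty, then the transfer of $y$ is zero.
\item If $\bigcap_iK_i$ is a single point $x$, then the transfer of $y$ is its image under the homomorphism $D_x\colon\prod_i\Gamma_i\to G_n$.
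\end{enumerate}
\end{lemma}

\begin{proof}
Represent $y$ by the shuffle product of cycles. Each symbol in this product has at least one entry from each $\Gamma_i$. If $x\notin K_i$, then the orbit of $x$ misses $K_i$. The entries from $\Gamma_i$ then have identity derivative, so the integrand vanishes at $x$.

The integrand is thus supported on $\bigcap_iK_i$. If this set is a point, then that point is fixed by the product and has Euler characteristic $1$.
\end{proof}

\begin{lemma}[Fubini]\label{fubini}
There is an equality $\Lambda_{n+1}\circ\sigma=\sigma\circ(2-\Lambda_n)$.
\end{lemma}

\begin{proof}
At the two rays in $\{0\}\times\RR$, the derivative of $g\times\id$ is $g\times\id$. These rays contribute $2\sigma$.

At a point $(x,t)$ with $x\neq 0$, the derivative is $D_xg\times\id$, independently of $t$. Each open cone $\alpha\neq 0$ in $\RR^n$ gives the three open cones $\alpha\times\{0\}$, $\alpha\times\RR_{>0}$ and $\alpha\times\RR_{<0}$. Together they carry $-1$ times the weight of $\alpha$. So the remaining rays contribute $-\sigma\Lambda_n$.
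\end{proof}

Applying the lemma twice gives $\Lambda_{n+2}\circ\sigma^2=\sigma^2\circ\Lambda_n$. The following therefore makes sense.

\begin{definition}
The \emph{link operator} $\Lambda\colon\cH_j\to\cH_j$, for $j>0$, is the colimit of the $\Lambda_n$ over even $n$. A linear map $u\colon\cH_j\to\QQ$ is an \emph{integral functional} if it takes integer values on the image of $\sH_j(G_n;\ZZ)$ for every $n$.
\end{definition}

\begin{observation}\label{closed}
If $u$ is an integral functional, then so is $u\circ\Lambda$. Cup products of integral functionals are integral as well. Indeed, by the universal coefficient theorem, on each $G_n$ an integral functional is the image of an integral cohomology class.
\end{observation}

\section{Torsion of flat bundles}

In this section we produce a class of degree four on which an integral functional is nonzero.

\subsection{Smooth thickenings}

Let $Z\to B$ be a \emph{flat bundle of cones} over a compact smooth manifold. By this we mean a bundle whose fiber is a cone and whose transition functions are locally constant conical homeomorphisms.

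An \emph{embedding} of $Z$ is a family of injective conical maps $\varphi_b\colon Z_b\to\RR^N$ with the following property. Locally on $B$, the fiber has a fixed finite covering by convex polyhedral cones, on each of which $\varphi_b$ is linear and depends smoothly on $b$.

Embeddings exist. If $g_i$ are flat trivializations over the members of a finite open cover, and $\rho_i$ is a subordinate partition of unity, take $\varphi_b=(\rho_i(b)g_i)_i$.

\begin{construction}\label{thicken}
Choose an embedding $\varphi$. Choose a finite open cover $\{U_i\}$ of $B$, a covering $\mathcal C_i$ of the fiber over each $U_i$ as above, and a subordinate partition of unity $\rho_i$. Fix a smooth function $\psi\colon(0,\infty)\to[0,\infty)$ that vanishes on $[1,\infty)$, has negative derivative on $(0,1)$, and tends to $\infty$ at $0$.

For $\varepsilon>0$ and $y\in S^{N-1}\smallsetminus\varphi_b(Z_b)$, put
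\[
\Phi_b(y)~:=~\sum_i\rho_i(b)\sum_{\alpha\in\mathcal C_i}\psi\bigl(d(y,\varphi_b\alpha)/\varepsilon\bigr)~,
\]
where $d$ is Euclidean distance and $S^{N-1}$ is the round sphere. Put $\Phi_b=\infty$ on $\varphi_b(Z_b)$. The \emph{thickening} of $Z$ is the family of sets
\[
W_b~:=~\{\Phi_b\geq 1\}~\subset~S^{N-1}~.
\]
\end{construction}

The squared distance to a smoothly varying convex cone is a $C^1$ function. So $\Phi$ is continuous with values in $[0,\infty]$, and it is $C^1$ wherever it is finite.

\begin{lemma}\label{regular}
For all small $\varepsilon$, no $\Phi_b$ has a critical value in $(0,\infty)$. Consequently $W\to B$ is a bundle of compact manifolds, and the inclusion $\varphi_b(Z_b)\cap S^{N-1}\subset W_b$ is a homology isomorphism.
\end{lemma}

\begin{proof}
Call a cone $\varphi_b\alpha$ \emph{active} at $(b,y)$ if it contributes a nonzero term to $\Phi_b(y)$. We claim that, for small $\varepsilon$, the active cones contain a common vector $e$ with $\langle y,e\rangle>0$.

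If not, there are counterexamples $(b_\nu,y_\nu)$ with $\varepsilon_\nu\to0$. We may assume that they converge to some $(b,y)$ and have the same set of active cones. Then $y=\varphi_b(x)$ for a point $x$ lying in all of these cones. Extend $x$ to a local flat section. For large $\nu$ the vector $e=\varphi_{b_\nu}(x)$ has the required property, which is a contradiction.

Now suppose $0<\Phi_b(y)<\infty$, and consider the tangent vector $v=\langle y,e\rangle y-e$ at $y$. Let $z$ be the point nearest to $y$ in an active cone. The gradient at $y$ of the squared distance to that cone is $2(y-z)$. By convexity of the cone, $\langle y-z,z\rangle=0$ and $\langle y-z,e\rangle\leq 0$. Hence
\[
\langle y-z,v\rangle~\geq~\langle y,e\rangle\,|y-z|^2~>~0~.
\]
So $v$ increases the distance to every active cone, and $d\Phi_b(v)<0$.

Ehresmann's theorem now shows that $W$ is a bundle. Each $W_b$ deformation retracts onto $\{\Phi_b\geq K\}$ for every $K\geq 1$. These sets form a basis of neighborhoods of the polyhedron $\varphi_b(Z_b)\cap S^{N-1}$, so the last statement follows from the continuity of \v Cech cohomology.
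\end{proof}

We regard $W$ as a smooth bundle, by replacing $\Phi$ with a smooth $C^1$ approximation near the level $1$. When $W$ is unipotent, we write $\tau(Z):=\tau(W)$.

\begin{lemma}\label{well-defined}
The class $\tau(Z)$ does not depend on any of the choices, and it is natural under pullback. Moreover $\tau(Z\times\RR)=-\tau(Z)$.
\end{lemma}

\begin{proof}
First fix the embedding. Decreasing $\varepsilon$ changes $W$ by an isotopy. Any two systems of the other choices extend to one system over $B\times[0,1]$. So the bundle $W$ depends only on the embedding, and indeed only on its class under deformation through embeddings in $\RR^N$.

Next compose the embedding with $\RR^N\subset\RR^N\times\RR$. Write the points of $S^N$ as $(y\cos\theta,\sin\theta)$ with $y\in S^{N-1}$. If $d$ is the distance from $y$ to a cone in $\RR^N$, then the squared distance from this point to the same cone is $d^2\cos^2\theta+\sin^2\theta$. For an active cone this increases with $|\theta|$. The new thickening is therefore the region $|\theta|\leq f(y)$ over $W$, where $f$ vanishes exactly on the vertical boundary of $W$. This is $W\times[0,1]$ with its corners rounded, so it has the same torsion by Theorem~\ref{torsion}(1).

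Any two embeddings $\varphi$ and $\varphi'$ are joined in $\RR^N\times\RR^{N'}$ by the family $((1-t)\varphi,t\varphi')$. This proves independence of choices. Naturality follows by pulling back the choices.

For the last statement, embed $Z\times\RR$ by $\varphi\times\id$ and use the cones $\alpha\times\RR$. The distances are now $d\cos\theta$, which decrease with $|\theta|$. Let $E$ be the fiberwise closure of $S^{N-1}\smallsetminus W$. The closed complement of the new thickening is a region $|\theta|\leq f(y)$ over $E$, where $f<\pi/2$ vanishes exactly on the vertical boundary of $E$. Up to isotopy and rounding of corners, this region is $E\times[-1,1]$. So the new thickening is the union of $W\times[-1,1]$ with the two polar caps $|\theta|\geq 1$, glued along $W\times\{\pm1\}$. The caps are trivial bundles. By Theorem~\ref{torsion}(1) and (2), the torsion is $\tau(W)-2\tau(W)$.
\end{proof}

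\begin{cor}\label{functional}
There is an integral functional $\tau\colon\cH_4\to\QQ$ with the following property. For a closed oriented $4$-manifold $B$ with a flat $G_n$-bundle $Z$, its value on the class of $B$ is $(-1)^n\langle\tau(Z),[B]\rangle$.
\end{cor}

\begin{proof}
The fibers of the thickening have the homology of $S^{n-1}$, with trivial monodromy. The displayed number is thus defined. It is an integer by Theorem~\ref{torsion}(4), and it is a bordism invariant which vanishes on trivial bundles. The quotient of the oriented bordism group $\Omega_4(\sB G_n)$ by $\Omega_4(\ast)$ is $\sH_4(G_n;\ZZ)$, so we get a homomorphism $\sH_4(G_n;\ZZ)\to\ZZ$. These homomorphisms are compatible with $\sigma$ by Lemma~\ref{well-defined}.
\end{proof}

\subsection{Locality}

A map $B\to\sB A_m$ and an embedding of $\RR^m$ in a closed PL $m$-manifold $M$ determine a flat bundle of cones $Z_M\to B$ with fiber $\sC(M)$. Its thickening is unipotent, since the elements of $A_m$ are isotopic to the identity.

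\begin{lemma}\label{locality}
The class $\tau(Z_M)$ is equal to $\tau(Z_{S^m})$.
\end{lemma}

\begin{proof}
Since $B$ is compact, the transition functions are supported in the interior of a PL ball $D$, which we regard as lying in both $M$ and $S^m$. Triangulate the two manifolds compatibly on $D$. Do this finely enough that the supports lie in a subcomplex $D_0$, and every simplex meeting $D_0$ has all its vertices in the interior of $D$.

Consider the barycentric coordinates of all vertices of the two manifolds, extended homogeneously to the cones. Let $\mu$ be the tuple of coordinates of vertices in $D_0$, and let $\kappa$ be the tuple of the others. The map $\kappa$ vanishes on $D_0$, so it is invariant under the transition functions. With $g_i$ and $\rho_i$ as before, the formula
\[
\varphi_b~=~\bigl(\kappa,(\rho_i(b)\,\mu g_i)_i\bigr)
\]
defines embeddings of $Z_M$ and of $Z_{S^m}$ in the same Euclidean space. They agree over $D$. On simplices that miss $D_0$ they do not depend on $b$, and there we use the cones on these simplices in every covering $\mathcal C_i$. Over $D$ we use the same coverings for both manifolds.

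Let $\lambda$ be the linear form with coefficient $+1$ on the coordinates of vertices outside the interior of $D$, and coefficient $-1$ on all other coordinates. Away from the apex, $\lambda$ is negative on the image of each simplex meeting $D_0$. It is positive on the image of each simplex not contained in $D$.

Take $\varepsilon$ small. Near the hemisphere $\{\lambda\geq0\}$, each of the two thickenings is independent of $b$. Near the hemisphere $\{\lambda\leq0\}$, the two thickenings coincide. After a small perturbation, independent of $b$, the equator $\{\lambda=0\}$ is transverse to their boundaries.

The equator then cuts each thickening into a common bundle $W_-$ and a trivial bundle, which meet in a trivial bundle. The bundle $W_-$ is unipotent by the Mayer--Vietoris sequence. By Theorem~\ref{torsion}(2), both classes equal $\tau(W_-)$.
\end{proof}

\subsection{Nonvanishing}

We first assemble, from known results, a PL bundle with a nonzero Borel number.

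\begin{lemma}\label{bundle}
There are a closed homology $5$-sphere $\Sigma$ and a PL bundle $E\to\Sigma$, whose fiber $M$ is closed, $7$-connected and of dimension $m\geq 19$, such that
\[
\sum_i(-1)^i\bigl\langle b\bigl(\sH_i(E/\Sigma)\bigr),[\Sigma]\bigr\rangle~\neq~0~.
\]
\end{lemma}

\begin{proof}
Let $X$ be a wedge of $k$ copies of $S^8$, with $k$ large, and let $Y$ be the classifying space of its based homotopy automorphisms. The homotopy fiber of $Y\to\sB\GL_k(\ZZ)$ is simply connected, and its homotopy groups through degree $7$ are finite. So $\pi_5(Y^+)\otimes\QQ\cong\sK_5(\ZZ)\otimes\QQ$, where the plus construction kills $\mathsf{SL}_k(\ZZ)$; compare~\cite{waldhausen}.

By Hausmann and Vogel~\cite{hv}, every element of $\pi_5(Y^+)$ is represented by a map to $Y$ from a closed homology $5$-sphere. We thus obtain a fibration with fiber $X$ over such a manifold $\Sigma$, whose local system $V=\sH_8$ satisfies $\langle b(V),[\Sigma]\rangle\neq0$.

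We now use the converse Riemann--Roch theorem of~\cite[\S10]{dww}. It states that a fibration with finite fibers over a finite complex is fiber homotopy equivalent to a bundle of compact topological manifolds, provided its $A$-theory Euler characteristic lifts along the fiberwise assembly map. Here the assembly map $X_+\wedge A(\ast)\to A(X)$ is at least $6$-connected, because both sides receive $7$-connected maps from $A(\ast)$; see~\cite{waldhausen}. As $\Sigma$ has dimension $5$, a lift exists.

Multiply the resulting bundle by a disc of large dimension, and let $E\to\Sigma$ be its vertical boundary. Choose the disc so that the fiber $M$ is $7$-connected and has odd dimension $m\geq19$. The bundle is orientable, since $\sH^1(\Sigma;\FF_2)=0$. By duality, its fiberwise homology consists of $V$ in degree $8$, of $V^*$ in degree $m-8$, and of trivial systems in degrees $0$ and $m$. The sum in the statement is therefore $2\langle b(V),[\Sigma]\rangle$.

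Finally, $\sH^4(E;\FF_2)\cong\sH^4(\Sigma;\FF_2)=0$. So the Kirby--Siebenmann class of the vertical tangent microbundle vanishes, and $E\to\Sigma$ admits the structure of a PL bundle~\cite[Essay~V]{ks}, \cite{bul}.
\end{proof}

\begin{prop}\label{seed}
For some $m$ there is a primitive class $x\in\sH_4(A_m)$ with $\tau(\cone x)\neq0$.
\end{prop}

\begin{proof}
Take the bundle of Lemma~\ref{bundle}. Pulling back $\sB\PL_c^\delta(M)\to\sB\PL_c(M)$ along its classifying map gives a fiber sequence
\[
\overline{\sB}(M)\longrightarrow\widetilde\Sigma\longrightarrow\Sigma~.
\]
Consider the Serre spectral sequence
\[
E^2_{p,q}=\sH_p\bigl(\Sigma,\ast;\sH_q(\overline{\sB}(M))\bigr)~\Longrightarrow~\sH_{p+q}\bigl(\widetilde\Sigma,\overline{\sB}(M)\bigr)~.
\]
By Corollary~\ref{local} the coefficients are untwisted for $q\leq5$. In this range $E^2_{p,q}=0$ unless $p=5$. The same corollary allows us to replace $\overline{\sB}(M)$ by $\sB A_m$ in the abutment through degree $5$. We conclude that $\sH_j(\widetilde\Sigma,\sB A_m)=0$ for $j\leq4$, and that there is a class $z\in\sH_5(\widetilde\Sigma,\sB A_m)$ mapping to $[\Sigma]$. Put
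\[
x~:=~\partial z~\in~\sH_4(A_m)~.
\]

The class $x$ maps to zero in $\sH_4(\widetilde\Sigma)$, while $\sH_j(A_m)\to\sH_j(\widetilde\Sigma)$ is injective for $j\leq3$. So the reduced coproduct of $x$ vanishes, and $x$ is primitive.

Represent a nonzero multiple of $z$ by a map $(B,\partial B)\to(\widetilde\Sigma,\sB A_m)$ from a compact oriented smooth $5$-manifold. Then $B$ carries a flat bundle with fiber $M$. Let $W\to B$ be a thickening of the associated bundle of cones. By Lemma~\ref{regular}, the fiberwise homology of $W$ is the pullback of $\sH_*(E/\Sigma)$ along the map $(B,\partial B)\to(\Sigma,\ast)$, which has nonzero degree.

Lemma~\ref{bundle} and Theorem~\ref{torsion}(3) now give $\langle\tau(W_{|\partial B}),[\partial B]\rangle\neq0$. Over $\partial B$ the structure group is $A_m$. By Lemma~\ref{locality} we may replace $M$ with $S^m$ there, and this number becomes a multiple of $\tau(\cone x)$.
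\end{proof}

\section{Homology classes from trees}

In this section we generate the classes of the main theorem from the class of Proposition~\ref{seed}.

\subsection{Suspensions with a common pole}

\begin{construction}\label{bouquet}
Let $p\geq2$. Choose disjoint $m$-simplices $D_1,\dots,D_p$ in the hyperplane $\RR^m\times\{-1\}\subset\RR^{m+1}$, and choose a point $s_i$ directly below the barycenter of each $D_i$. Consider the bipyramids
\[
K_i~:=~(0*D_i)\cup(s_i*D_i)~.
\]
Any two of them meet only at the origin.

Let the $i$-th factor of $A_m^p$ act on the interior of $D_i$. Extend this action to $K_i$ by coning to $0$ and to $s_i$, and extend it to the rest of $\RR^{m+1}$ by the identity. This defines a homomorphism
\[
\sJ\colon A_m^p\longrightarrow A_{m+1}~.
\]
For classes $y_i\in\sH_*(A_m)$, we write $\sJ(y_1,\dots,y_p)$ for the image of $y_1\times\dots\times y_p$.
\end{construction}

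\begin{lemma}\label{detect}
Let $p\geq2$, and let $y_1,\dots,y_p\in\sH_*(A_m)$ have positive degree.
\begin{enumerate}
\item For any embedding of $\RR^{m+1}$ in a PL $(m+1)$-manifold $M$, there is an equality in $\cH_*$
\[
\tr_M\,\sJ(y_1,\dots,y_p)~=~\cone(y_1\cdots y_p)~.
\]
\item Suppose $m$ is even, and let $w\in\sH_*(A_{m+1})$ be the primitive part of $\sJ(y_1,\dots,y_p)$. Then
\[
\Lambda(\cone w)~=~\cone(y_1\cdots y_p)~.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The homomorphism $D_0\circ\sJ\colon A_m^p\to G_{m+1}$ is the homogeneous extension of the action on $D_1\sqcup\dots\sqcup D_p$. These simplices lie in one face of a box centered at the origin. So this homomorphism sends $y_1\times\dots\times y_p$ to $\cone(y_1\cdots y_p)$. Statement (1) now follows from Lemma~\ref{excision}(2).

For (2), the class $\cone w$ comes from $G_{m+2}$, and $m+2$ is even. So $\Lambda$ is computed on it by $\Lambda_{m+2}$. By Lemma~\ref{excision}(1), the composite $\Lambda_{m+2}\circ\cone$ annihilates products of classes of positive degree in $\sH_*(A_{m+1})$. By Observation~\ref{hopf}, we may therefore replace $w$ with $\sJ(y_1,\dots,y_p)$.

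Choose the embedding $\RR^{m+1}\subset S^{m+1}$ so that, on the bipyramids, it is a dilation into the top face of the cube, carrying the origin to the center of that face. The cones on the $K_i$ then meet in a single ray. The derivative of $\cone\circ\sJ$ at that ray is $\sigma\circ D_0\circ\sJ$. Another application of Lemma~\ref{excision}(2) completes the proof.
\end{proof}

\subsection{The recursion}

\begin{definition}
A graded subspace $V\subset\sH_*(A_m)$, finite dimensional in each degree, is \emph{detected} if for each nonzero homogeneous $v\in V$ there is an integral functional $u$ with $u(\cone v)\neq0$.
\end{definition}

By~(\ref{cs}), suspension carries a detected space of primitives isomorphically onto a detected space of primitives.

\begin{lemma}\label{products}
Let $V\subset\sH_*(A_m)$ be a detected space of primitives, concentrated in positive even degrees. Then multiplication $\Sym(V)\to\sH_*(A_m)$ is injective, and its image is detected.
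\end{lemma}

\begin{proof}
Choose a homogeneous basis $\{y_i\}$ of $V$. Taking integral linear combinations, we find integral functionals $u_i$, each of the degree of $y_i$, such that $u_i(\cone y_j)$ is nonzero exactly when $i=j$.

The $y_i$ are primitive and $\cone$ is a map of coalgebras. So the pairing
\[
\bigl\langle u_{i_1}\cdots u_{i_q},\cone(y_{j_1}\cdots y_{j_p})\bigr\rangle
\]
vanishes if $q>p$. If $q=p$, it is nonzero exactly when the two multisets of indices agree. In each degree the matrix of these pairings is therefore triangular with nonzero diagonal. The cup products are integral by Observation~\ref{closed}.
\end{proof}

\begin{prop}\label{recursion}
There is an even integer $n_0$ with the following property. For each $h\geq0$, the group $\sH_*(A_{n_0+2h})$ contains a detected space of primitives $V^h$. It is concentrated in degrees $4r$ with $r\geq1$, and has dimension $t(r,h)$ in degree $4r$.
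\end{prop}

\begin{proof}
Take the class $x$ of Proposition~\ref{seed}, and suspend it if necessary so that it lies in $\sH_4(A_{n_0})$ with $n_0$ even. Let $V^0$ be its span. This is detected by the functional of Corollary~\ref{functional}.

Suppose that $V^h$ has been constructed, and put $m=n_0+2h$. Choose a homogeneous basis of $V^h$. For each monomial $y_1\cdots y_p$ in this basis with $p\geq2$, take the primitive part $w\in\sH_*(A_{m+1})$ of $\sJ(y_1,\dots,y_p)$. By Lemma~\ref{detect}(2),
\[
(u\circ\Lambda)(\cone w)~=~u\bigl(\cone(y_1\cdots y_p)\bigr)
\]
for every integral functional $u$. Lemma~\ref{products} and Observation~\ref{closed} then show that the classes $w$ are linearly independent and span a detected space.

Let $V^{h+1}\subset\sH_*(A_{m+2})$ be spanned by the classes $\susp w$ together with $\susp^{2h+2}x$. The former have degree at least $8$ and the latter has degree $4$. So $V^{h+1}$ is a detected space of primitives, and
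\[
V^{h+1}~\cong~\QQ x\oplus\Sym^{\geq2}(V^h)~.
\]
A tree of height at most $h+1$ is either a single vertex or a multiset of at least two trees of height at most $h$. The dimensions therefore satisfy the same recursion as the numbers $t(r,h)$.
\end{proof}

\subsection{Milnor's conjecture}

We can now prove the results stated in the introduction, with $n_0$ as in Proposition~\ref{recursion}.

\begin{theorem}\label{main}
Let $r\geq2$ and $h\geq1$, and let $M$ be a nonempty oriented PL manifold of dimension $n\geq n_0+2h$. Then there is a surjection
\[
\sH_{4r+1}\bigl(\sB\PL_c(M),\sB\PL_c^\delta(M);\ZZ\bigr)\longrightarrow\ZZ^{t(r,h)}~.
\]
\end{theorem}

\begin{proof}
Suspend $V^{h-1}$ until it lies in $\sH_*(A_{n-1})$, and choose a homogeneous basis of it. There are $t:=t(r,h)$ monomials $y_1\cdots y_p$ of degree $4r$ in this basis with $p\geq2$. By Lemma~\ref{products}, there are integral functionals $u_1,\dots,u_t$ whose matrix of values on the classes $\cone(y_1\cdots y_p)$ is nonsingular. Consider the composite
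\[
\sH_{4r+1}\bigl(\sB\PL_c(M),\sB\PL_c^\delta(M);\ZZ\bigr)
\xrightarrow{~\partial~}\sH_{4r}\bigl(\PL_c^\delta(M);\ZZ\bigr)
\xrightarrow{~(u_i\circ\tr_M)_i~}\ZZ^t~.
\]

Choose an embedding $\RR^n\subset M$. Nonzero multiples of the classes $\sJ(y_1,\dots,y_p)$ lift to $\sH_{4r}(A_n;\ZZ)$. Their images in $\sH_{4r}(\sB\PL_c(M);\ZZ)$ vanish, because $\PL_c(\RR^n)$ is contractible. So their images in $\sH_{4r}(\PL_c^\delta(M);\ZZ)$ lie in the image of $\partial$.

By Lemma~\ref{detect}(1), they are sent to $t$ linearly independent elements of $\ZZ^t$. The image of the composite is thus a subgroup of rank $t$, which is isomorphic to $\ZZ^t$.
\end{proof}

\begin{cor}\label{milnor-fails}
Let $p$ be a prime and let $n\geq n_0+2$.
\begin{enumerate}
\item For no nonempty oriented PL $n$-manifold $M$ is $\sB\PL_c^\delta(M)\to\sB\PL_c(M)$ an isomorphism on $\FF_p$ homology. The relative homology in degree $4r+1$ has dimension at least $t(r,h)$ whenever $r\geq2$ and $n\geq n_0+2h$.
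\item The space $\BG_n$ is not $\FF_p$-acyclic.
\item The group $\pi_{n+4r}\bigl(\BG_n\bigr)$ has rank at least $t(r,h)$ whenever $r\geq1$ and $n\geq n_0+2h$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) follows from Theorem~\ref{main} and the universal coefficient theorem, since $t(r,1)=1$.

By Theorem~\ref{MT}, the loop space $\Omega^n\BG_n$ has the integral homology of $A_n$. In particular it is connected. Suppose the simply connected space $\BG_n$ were $\FF_p$-acyclic. Its homotopy groups would be uniquely $p$-divisible, and hence so would the reduced integral homology of this loop space. But Theorem~\ref{main}, applied to $M=\RR^n$, gives a surjection $\sH_8(A_n;\ZZ)\to\ZZ$. This proves (2).

The rational homotopy groups of a connected loop space are the primitives in its rational homology~\cite{mm}. Suspending $V^h$ to $\sH_*(A_n)$ therefore proves (3).
\end{proof}

\begin{remark}
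The proof of Proposition~\ref{recursion} uses nothing about $x$ except that it is primitive, detected, and of positive even degree. Any further class of this kind generates its own family of trees. We do not claim that the bounds above are sharp.
\end{remark}

\end{document}
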